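\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\bR}{\mathbf R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Frac}{Frac}
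\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Vanishing cannot be restored by alterations]{Grauert--Riemenschneider vanishing cannot be restored by alterations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F17, 13D45, 13D05, 13A35, 14B05, 14G17}
\keywords{alterations, vanishing theorems, Cohen--Macaulay complexes, projective dimension, mixed characteristic}

\begin{document}

\begin{abstract}
We show that every excellent local domain of dimension at least three and positive residue characteristic has a finite extension over which no regular alteration satisfies Grauert--Riemenschneider vanishing. In fact $\bR\pi_*\cO_Y$ has depth exactly two for every sufficiently large normal alteration $\pi:Y\to\Spec R$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GR} Grauert and Riemenschneider showed that, in characteristic zero, $R^j\pi_*\omega_Y=0$ for $j>0$ whenever $\pi$ is a proper generically finite map from a smooth variety $Y$. Roberts \cite{Rob} made this a tool of local algebra. If $(R,\m)$ is a $d$-dimensional local domain essentially of finite type over a field of characteristic zero and $\pi:Y\to\Spec R$ is a regular alteration, then by duality
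\begin{equation}\label{eq.GR}
H^i_\m(\bR\pi_*\cO_Y)=0\qquad\text{for all } i<d.
\end{equation}
Thus $\bR\pi_*\cO_Y$ behaves like a Cohen--Macaulay $R$-algebra, although its cohomology is finitely generated. This underlies the Kunz-type theorem of Ma and Schwede \cite{MS}, by which such a ring is regular exactly when all these complexes have projective dimension zero.

In residue characteristic $p>0$, the vanishing \eqref{eq.GR} can fail for a given $Y$; see \cite{HK,BBK}, and \cite{Bau,BKR} for positive results. It is natural to hope that a further alteration removes the failure. The standard counterexamples, which are cones, are repaired by Frobenius (Remark~\ref{rmk.sharp}). Moreover, by theorems of Hochster--Huneke \cite{HH} and Bhatt \cite{Bha12,Bha20}, every class in \eqref{eq.GR} dies on some larger alteration, so the vanishing does hold in the limit.

We prove that the limit is not attained at any sufficiently high finite level. This is so for every ring of dimension at least three, in both equal and mixed characteristic.

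\begin{mainthm}
Suppose $(R,\m)$ is an excellent local domain of dimension $d\geq3$ with residue characteristic $p>0$. There are a module-finite, generically separable extension domain $S\supseteq R$ and a nonzero ideal $\fa\subseteq S$ such that the following hold for every alteration $\pi:Y\to\Spec R$ that factors through $\Spec S$.
\begin{itemize}
\item[(a)] If $Y$ is regular, then $H^{d-1}_\m(\bR\pi_*\cO_Y)\neq0$.
\item[(b)] If $Y$ is normal and $\fa\cO_Y$ is invertible, then $H^i_\m(\bR\pi_*\cO_Y)\neq0$ precisely for $2\leq i\leq d$.
\end{itemize}
In particular, if $R$ has a dualizing complex and $Y$ is regular, then $R^1\pi_*\omega_Y\neq0$. If also $\fa\cO_Y$ is invertible, then $R^j\pi_*\omega_Y\neq0$ for all $1\leq j\leq d-2$.
\end{mainthm}

The projective dimension zero statement of \cite{MS} is confined to characteristic zero. The Main Theorem shows that in residue characteristic $p$ the correct value is $d-2$. Here a property holds for all \emph{sufficiently large} alterations if it holds for all those factoring through some fixed one.

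\begin{corollary}\label{cor.Kunz}
Suppose $R$ is an excellent regular local ring of dimension $d\geq3$ and residue characteristic $p>0$. Then $\pd_R\bR\pi_*\cO_Y\leq d-2$ for every normal alteration $\pi:Y\to\Spec R$, with equality for every sufficiently large one.

Consequently, a local domain of dimension $d\geq3$ essentially of finite type over a field of characteristic $p$ is regular if and only if the supremum of $\pd\bR\pi_*\cO_Y$ over its regular alterations is $d-2$.
\end{corollary}

The closest earlier results concern other properties that covers cannot repair. Bhatt \cite{Bha14} found rings of characteristic $p$ with no module-finite Cohen--Macaulay extension; see \cite{ST} for mixed characteristic. His obstruction is a non-torsion class in $p$-adic cohomology, which persists by a trace argument. It does not obstruct \eqref{eq.GR}: the cone over an ordinary abelian surface has such a class, yet the blowup of its vertex satisfies \eqref{eq.GR}. Van Dobben de Bruyn \cite{vDdB} constructed a surface that is dominated by no smooth proper variety lifting to characteristic zero. Our method also gives a counterpart of his theorem for liftings modulo $p^2$ (Theorem~\ref{thm.W2}).

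Since no individual class in \eqref{eq.GR} persists, we argue by infinite descent instead. We write down a system of equations with integer coefficients and adjoin an approximate solution to $R$. If $H^2_\m(\bR\pi_*\cO_Y)$ vanishes, then every approximate solution on $Y$ is the $p$-th power of another one. This makes a nonzero divisor on $Y$ infinitely $p$-divisible. The proof of (b) is elementary, and (a) follows from the same argument and principalization on threefolds.

Iyengar, Ma, Schwede and Walker ask whether a ring of positive or mixed characteristic has a maximal Cohen--Macaulay complex that is a dg algebra, or even a graded-commutative dg algebra \cite[Question 3.21]{IMSW}. The Main Theorem shows that regular alterations, which answer this in characteristic zero, cannot do so in general. In Proposition~\ref{prop.cdga} we also answer the graded-commutative question negatively in characteristic $p$. We do not settle the question for arbitrary dg algebras, nor the following geometric form of it.

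\begin{question}
Does every excellent local domain have a possibly non-normal alteration satisfying \eqref{eq.GR}?
\end{question}

\section{Preliminaries}

An \emph{alteration} is a proper, dominant, generically finite morphism of integral schemes. It is normal or regular if its source is. Let $(R,\m)$ be a Noetherian local ring and $C$ a bounded complex with finitely generated cohomology. The depth of $C$ is the least $i$ with $H^i_\m(C)\neq0$. If $C$ is nonzero and has finite projective dimension, then by \cite{FI}
\begin{equation}\label{eq.AB}
\pd_R C+\depth C=\depth R.
\end{equation}

Suppose $R$ is an excellent local domain of dimension $d$, and $\pi:Y\to\Spec R$ is an alteration with closed fiber $Z$. Then $H^i_\m(\bR\pi_*\cO_Y)=H^i_Z(Y,\cO_Y)$, which is zero for $i=0$ (if $d>0$) and for $i>d$. If $R$ has a dualizing complex and $Y$ is regular, this module is the Matlis dual of $R^{d-i}\pi_*\omega_Y$.

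We record a standard consequence of local duality.

\begin{lemma}\label{lem.localize}
If $\fp\in\Spec R$ and $H^j_{\fp R_\fp}(C_\fp)\neq0$, then $H^{j+e}_\m(C)\neq0$, where $e=\dim R/\fp$.
\end{lemma}
\begin{proof}
Choose a prime $\mathfrak P$ of $\widehat R$, minimal over $\fp\widehat R$, with $\dim\widehat R/\mathfrak P=e$. By faithfully flat base change we may replace $(R,\fp)$ by $(\widehat R,\mathfrak P)$. Then $R$ has a normalized dualizing complex $\omega^\bullet$, and $\omega^\bullet_\fp[-e]$ is one for $R_\fp$. The hypothesis says that $\Ext_R^{-j-e}(C,\omega^\bullet)_\fp\neq0$. The Matlis dual of $\Ext_R^{-j-e}(C,\omega^\bullet)$ is $H^{j+e}_\m(C)$.
\end{proof}

The next result is needed only for part (a) of the Main Theorem.

\begin{theorem}[Cossart--Piltant, {\cite[\S4]{CP08}, \cite[\S4]{CP19}}]\label{thm.CP}
Let $Y$ be an integral, regular, excellent Noetherian scheme of dimension three and $\mathcal I\subseteq\cO_Y$ a nonzero ideal. There is a finite composition $f:Y'\to Y$ of blowups along regular centers such that $\mathcal I\cO_{Y'}$ is invertible.
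\end{theorem}

For such an $f$, the scheme $Y'$ is regular and $\bR f_*\cO_{Y'}=\cO_Y$.

\subsection{Poles along the closed fiber}

Suppose $D$ is an effective Cartier divisor on $Y$ with support $Z$, and put $\cO_Y(*D)=\bigcup_m\cO_Y(mD)$. The inclusion of $Y\setminus Z$ is affine, so
\begin{equation}\label{eq.poles}
H^i_\m(\bR\pi_*\cO_Y)=H^{i-1}\bigl(Y,\cO_Y(*D)/\cO_Y\bigr).
\end{equation}
We need the following form of the familiar negativity of exceptional divisors; compare \cite{Mum}.

\begin{lemma}\label{lem.negativity}
Suppose $R$ is an excellent local domain of dimension $d\geq2$ and $Y\to\Spec R$ is a normal alteration. Let $D$ be an effective Cartier divisor with support $Z$ such that $\cO_Y(-D)$ is globally generated. If $c\geq0$ is rational and $cD$ is Cartier, then
\[
H^0\bigl(Y,\cO_Y(*D)/\cO_Y(cD)\bigr)=0.
\]
\end{lemma}
\begin{proof}
Suppose there is a nonzero section. Represent it on an open cover by $f_\alpha\in\Gamma(U_\alpha,\cO_Y(*D))$ with $f_\alpha-f_\beta\in\cO_Y(cD)$. For each component $E$ of $Z$, the number
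\[
\max\{c,\ -\ord_E f_\alpha/\ord_E D\}
\]
is the same for all $U_\alpha$ meeting $E$. By normality the largest of these numbers exceeds $c$. Write it as $a/b$ with $a,b$ positive integers. Then $f_\alpha^b$ is a section of $\cO_Y(aD)$, and
\[
\ord_E(f_\alpha^b-f_\beta^b)\geq-\bigl(c+(b-1)a/b\bigr)\ord_ED>-a\ord_ED
\]
for every $E$ meeting $U_\alpha\cap U_\beta$. So the $f_\alpha^b$ glue to a nonzero section $s$ of $\cO_Y(aD)|_{Z_{\mathrm{red}}}$.

Each $E$ is integral and proper over a field, and $\cO_Y(-aD)|_E$ is globally generated. Hence $s|_E$ is either zero or nowhere vanishing. Therefore the locus $Z_0$ where $s\neq0$ is nonempty, open and closed in $Z_{\mathrm{red}}$, and $\cO_Y(aD)$ is trivial on it.

Let $Y\xrightarrow{g}Y'\to\mathbb P^N_R$ be the Stein factorization of the map given by generating sections of $\cO_Y(-D)$. Then $g(Z_0)$ is a finite set of closed points. As $g$ has connected fibers, any $\xi\in g(Z_0)$ is isolated in the closed fiber of $Y'$. That fiber is the support of a Cartier divisor, since $\cO_Y(D)$ and its canonical section descend to $Y'$. Thus $\dim\cO_{Y',\xi}\leq1$. But $R$ is universally catenary, so the dimension formula gives $\dim\cO_{Y',\xi}=d$, a contradiction.
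\end{proof}

\begin{corollary}\label{cor.depth2}
With $R$ as above, $\depth\bR\pi_*\cO_Y\geq2$ for every normal alteration $\pi:Y\to\Spec R$.
\end{corollary}
\begin{proof}
Let $f:Y'\to Y$ be the normalized blowup of $\m\cO_Y$. Since $f_*\cO_{Y'}=\cO_Y$, the module $H^1_\m(\bR\pi_*\cO_Y)$ injects into $H^1_\m(\bR(\pi f)_*\cO_{Y'})$. The latter is zero by \eqref{eq.poles} and Lemma~\ref{lem.negativity}.
\end{proof}

\section{The main result}

\subsection{An aside on linear algebra}

Fix integers $n\geq2$ and $r\geq0$. Let $X=(X_{ij})$ be a matrix of indeterminates, with $0\leq i\leq r$ and $1\leq j\leq n$. For a vector $y=(y_1,\dots,y_n)$, write $y^{[e]}=(y_1^e,\dots,y_n^e)$, and likewise for matrices. Put
\[
v_{ijl}(X;y)=X_{ij}y_l-X_{il}y_j,
\]
with $v_{ijl}=0$ unless $0\leq i\leq r$. Define
\[
g_{mj}(X;y)=\sum_{l=1}^n v_{m-l,j,l}(X;y)\qquad(1\leq m\leq r+n,\quad 1\leq j\leq n-1).
\]
These $(r+n)(n-1)$ forms are bilinear in $X$ and $y$ and have integer coefficients. For large $r$ there are fewer of them than entries of $X$, yet they control all the minors.

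\begin{lemma}\label{lem.minors}
Let $A$ be a local ring and let $y_1,\dots,y_n\in A$, with at least one a unit. Then each linear form $v_{ijl}(X;y)$ is an $A$-linear combination of the forms $g_{mj}(X;y)$.
\end{lemma}
\begin{proof}
Say $y_h$ is a unit. Since $y_hv_{ijl}=y_jv_{ihl}-y_lv_{ihj}$, the span of all the minors is generated by the $v_{ihl}$ with $l\neq h$. Together with the $X_{ih}$, these form a basis of the module of linear forms. So the span is a direct summand, and by Nakayama's lemma we may assume that $A$ is a field.

It now suffices to show that a matrix $x$ over $A$ which annihilates every $g_{mj}$ annihilates every $v_{ijl}$. In $A[T]$ put
\[
x_j(T)=\sum_i x_{ij}T^i,\qquad y(T)=\sum_l y_lT^l\neq0,\qquad u(T)=\sum_l x_l(T)T^l,
\]
and $P_j=x_j(T)y(T)-y_ju(T)$. For $j<n$ we have $P_j=\sum_m g_{mj}(x;y)T^m=0$. Since $\sum_{j=1}^nT^jP_j=0$, also $P_n=0$. Thus $x_j(T)=y_ju(T)/y(T)$ for all $j$, and so $x_j(T)y_l=x_l(T)y_j$.
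\end{proof}

\subsection{Approximate solutions}

For the rest of this section fix a prime $p$ and take $r=n(n-1)$. Then $(r+n)(n-1)=rn$, so we may relabel the forms $g_{mj}$, in any order, as $G_{ij}$ with $1\leq i\leq r$ and $1\leq j\leq n$. Let $X_0=(X_{01},\dots,X_{0n})$ be the zeroth row of $X$. Our equations are
\begin{equation}\label{eq.system}
\Phi_{ij}(X)=X_{ij}^p-G_{ij}\bigl(X;X_0^{[p]}\bigr)\in\ZZ[X]\qquad(1\leq i\leq r,\quad1\leq j\leq n).
\end{equation}

\begin{definition}\label{def.approx}
Let $D$ be an effective Cartier divisor on a Noetherian scheme $Y$, and assume that the function $p$ lies in the ideal $\cO_Y(-2pD)$. An \emph{approximate solution along $D$} is a matrix of sections
\[
x_{ij}\in\Gamma\bigl(Y,\cO_Y/\cO_Y(-pD)\bigr)\qquad(0\leq i\leq r,\quad1\leq j\leq n)
\]
with the following property. For each point $\xi\in D$, with $A=\cO_{Y,\xi}$ and $t\in A$ a local equation of $D$, lifts of the $x_{ij}$ to $A$ satisfy
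\begin{itemize}
\item[(i)] $(x_{01},\dots,x_{0n})A=tA$, and
\item[(ii)] $\Phi_{ij}(x)\in t^{2p}A$ for all $i\geq1$ and all $j$.
\end{itemize}
\end{definition}

These conditions do not depend on the lifts. For (i) this is Nakayama's lemma. For (ii), changing an element by a multiple of $t^p$ changes its $p$-th power by an element of $(p,t^{p^2})\subseteq t^{2p}A$, while $G_{ij}$ is bilinear and the entries of $x_0^{[p]}$ are divisible by $t^p$.

The following descent step is the heart of the paper. Extracting cohomology classes from the cokernel of Frobenius goes back to the study of Kodaira non-vanishing by Mumford, Tango and Raynaud \cite{Mum,Tan,Ray}. The point of the system \eqref{eq.system} is that it reproduces itself when those classes vanish.

\begin{proposition}\label{prop.descent}
Suppose $Y$ is a normal integral Noetherian scheme and $D$ is an effective Cartier divisor carrying an approximate solution. Assume that
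\[
H^0\bigl(Y,\cO_Y(pD)/\cO_Y\bigr)=0\qquad\text{and}\qquad H^1\bigl(Y,\cO_Y(D)/\cO_Y\bigr)=0.
\]
Then $D=pD'$ for an effective Cartier divisor $D'$ that carries an approximate solution.
\end{proposition}
\begin{proof}
Since $p\in\cO_Y(-pD)$, taking $p$-th powers gives well-defined additive maps of sheaves
\[
F:\cO_Y(D)/\cO_Y\to\cO_Y(pD)/\cO_Y,\qquad F_0:\cO_Y/\cO_Y(-D)\to\cO_Y/\cO_Y(-pD).
\]
Both are injective because $Y$ is normal. The hypotheses and the long exact sequence give
\begin{equation}\label{eq.coker}
H^0(Y,\coker F)=0.
\end{equation}

Let $x$ be an approximate solution. At a point $\xi\in D$ we use $A$ and $t$ as in Definition~\ref{def.approx}, choose lifts of the $x_{ij}$, and put $y_j=x_{0j}/t\in A$. One of the $y_j$ is a unit. The ring $\bar A=A/t^pA$ has characteristic $p$; let $\bar A^p$ denote its subring of $p$-th powers.

\smallskip
\emph{Step 1: every minor $v_{ijl}(x;y^{[p]})$ lies in $\bar A^p$.}
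For $a\geq1$, condition (ii) reads
\[
x_{ab}^p\equiv t^p\,G_{ab}(x;y^{[p]})\pmod{t^{2p}}.
\]
By normality $x_{ab}/t\in A$, and then $G_{ab}(x;y^{[p]})=(x_{ab}/t)^p$ in $\bar A$. By Lemma~\ref{lem.minors} we can write $v_{ijl}(X;y)=\sum c_{ab}G_{ab}(X;y)$ with $c_{ab}\in A$. Apply the Frobenius of $\bar A$ to the coefficients of this identity of linear forms, and then set $X=x$. We obtain
\[
v_{ijl}(x;y^{[p]})=\sum c_{ab}^p\,G_{ab}(x;y^{[p]})=\Bigl(\sum c_{ab}\,x_{ab}/t\Bigr)^p\quad\text{in }\bar A.
\]
This holds for all rows, including $i=0$.

\smallskip
\emph{Step 2: every entry $x_{il}$ lies in $\bar A^p$.}
Fix $0\leq i\leq r$. The open sets $U_j\subseteq D$ on which $x_{0j}$ generates $\cO_Y(-D)$ cover $D$. At a point of $U_j$, the element $x_{ij}$ is determined modulo $t^p$, and $x_{0j}^p$ is determined up to a factor in $1+t^pA$. Hence
\[
f_j=x_{ij}/x_{0j}^p
\]
is a well-defined section of $\cO_Y(pD)/\cO_Y$ over $U_j$. At a point of $U_j\cap U_l$ we have
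\[
f_j-f_l=\frac{v_{ijl}(x;y^{[p]})}{(ty_jy_l)^p},
\]
which is in the image of $F$ by Step 1. So the $f_j$ define a global section of $\coker F$, and this section is zero by \eqref{eq.coker}.

Thus for $\xi\in U_j$ there is $h\in A$ with $x_{ij}/(ty_j)^p\equiv(h/t)^p$ modulo $A$. In other words, $x_{ij}=(hy_j)^p$ in $\bar A$. For any other index $l$ it follows that
\[
x_{il}=y_j^{-p}\bigl(x_{ij}y_l^p-v_{ijl}(x;y^{[p]})\bigr)\in\bar A^p.
\]

\smallskip
\emph{Step 3: the $p$-th roots form an approximate solution.}
By Step 2 and the injectivity of $F_0$, there are unique global sections $x'_{ij}$ of $\cO_Y/\cO_Y(-D)$ with $F_0(x'_{ij})=x_{ij}$. Choose lifts of them to $A$. Then $x'^{[p]}$ is a lift of $x$, so it satisfies (i) and (ii).

By (i), some $\tau=x'_{0j}$ has $\tau^pA=tA$, and $(x'_{0l}/\tau)^p\in A$ for all $l$. By normality $(x'_{01},\dots,x'_{0n})A=\tau A$. Therefore the $\mathbb Q$-divisor $D'=\frac1pD$ is effective and Cartier, with local equation $\tau$. The $x'_{ij}$ are sections of $\cO_Y/\cO_Y(-pD')$ satisfying (i) for $D'$, and $p\in\cO_Y(-2pD)\subseteq\cO_Y(-2pD')$.

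Finally, $\Phi_{ij}$ has integer coefficients and $p\in t^{2p}A$, so
\[
\Phi_{ij}(x')^p\equiv\Phi_{ij}(x'^{[p]})\equiv0\pmod{t^{2p}}.
\]
Normality gives $\Phi_{ij}(x')\in t^2A=\tau^{2p}A$, which is (ii) for $D'$.
\end{proof}

\begin{theorem}\label{thm.H2}
Suppose $(R,\m)$ is an excellent local domain of dimension at least two and $\pi:Y\to\Spec R$ is a normal alteration. Let $D$ be an effective Cartier divisor whose support is the closed fiber, with $\cO_Y(-D)$ globally generated. If $D$ carries an approximate solution, then $H^2_\m(\bR\pi_*\cO_Y)\neq0$.
\end{theorem}
\begin{proof}
Suppose not, so that $H^1(Y,\cO_Y(*D)/\cO_Y)=0$ by \eqref{eq.poles}. We show by induction on $e\geq0$ that $D_e=p^{-e}D$ is Cartier and carries an approximate solution.

Assume this for $e$. By Lemma~\ref{lem.negativity} with $c=0$,
\[
H^0\bigl(\cO_Y(pD_e)/\cO_Y\bigr)\subseteq H^0\bigl(\cO_Y(*D)/\cO_Y\bigr)=0.
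\]
In the exact sequence
\[
H^0\bigl(\cO_Y(*D)/\cO_Y(D_e)\bigr)\to H^1\bigl(\cO_Y(D_e)/\cO_Y\bigr)\to H^1\bigl(\cO_Y(*D)/\cO_Y\bigr),
\]
the left term vanishes by Lemma~\ref{lem.negativity} with $c=p^{-e}$, and the right term vanishes by assumption. So Proposition~\ref{prop.descent} applies to $D_e$, which completes the induction.

It follows that every coefficient of the nonzero divisor $D$ is divisible by every power of $p$. This is impossible.
\end{proof}

\subsection{Proof of Main Theorem}

It remains to produce approximate solutions. We can do so because \eqref{eq.system} has exactly one monic equation for each entry outside the zeroth row.

\begin{proof}[Proof of Main Theorem]
Fix a separable closure $K^s$ of $\Frac R$. Choose a system of parameters $z_1,\dots,z_d$ of $R$, with $z_1=p$ if $R$ has mixed characteristic. In that case let $w_1\in K^s$ satisfy $w_1^{2p}=p$. In characteristic $p$ let $w_1=z_1$. In both cases put $w_j=z_j$ for $j\geq2$, and $R'=R[w_1]$.

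Fix $n$ with $2\leq n\leq d$. Substitute $X_{0j}=w_j$ in the corresponding system \eqref{eq.system}, and for an integer $N\geq2p$ set
\begin{equation}\label{eq.B}
B_n=R'[X_{ij}:1\leq i\leq r,\ 1\leq j\leq n]\big/\bigl(\Phi_{ij}-w_1^NX_{ij}\bigr).
\end{equation}
Each relation is $X_{ij}^p$ minus a polynomial of degree at most one. So $B_n$ is a free $R'$-module of rank $p^{rn}$.

In characteristic $p$, the Jacobian matrix of the relations is $-(M+w_1^NI)$, where $M$ is a matrix over $R'$ that does not depend on $N$. The powers of $w_1$ are distinct, so we can choose $N$ to make its determinant nonzero. Then $B_n$ is generically \'etale over $R'$. Hence in either characteristic there is an $R'$-algebra map $B_n\to K^s$.

Let $S\subseteq K^s$ be generated by the images of $B_2,\dots,B_d$. Put
\[
\fa_n=(w_1,\dots,w_n)S,\qquad\fa=\fa_2\cdots\fa_d.
\]
For each $n$ choose a minimal prime $\fp_n$ of $(z_1,\dots,z_n)R$ with $\dim R/\fp_n=d-n$. It has height $n$, since $R$ is a catenary local domain.

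\smallskip
\emph{Claim. If $\rho:W\to\Spec R_{\fp_n}$ is a normal alteration that factors through $\Spec S_{\fp_n}$, and $\fa_n\cO_W$ is invertible, then $H^2_{\fp_nR_{\fp_n}}(\bR\rho_*\cO_W)\neq0$.}

Write $\fa_n\cO_W=\cO_W(-D)$. This sheaf is globally generated, and the support of $D$ is the closed fiber. We have $p\in\cO_W(-2pD)$, because $p$ is either $0$ or $w_1^{2p}$. Let $x$ be the matrix with zeroth row $(w_1,\dots,w_n)$ whose other entries are the images of the $X_{ij}$. Condition (i) of Definition~\ref{def.approx} holds by construction. Condition (ii) holds because $\Phi_{ij}(x)=w_1^Nx_{ij}$ and $N\geq2p$. So the claim follows from Theorem~\ref{thm.H2}.

\smallskip
For (b), each $\fa_n\cO_Y$ is invertible, being a factor of an invertible ideal. Apply the claim to $W=Y\times_RR_{\fp_n}$. Lemma~\ref{lem.localize} then gives $H^{2+d-n}_\m(\bR\pi_*\cO_Y)\neq0$ for $2\leq n\leq d$. These are the degrees $2,\dots,d$. The other degrees vanish by Corollary~\ref{cor.depth2} and for dimension reasons.

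For (a), let $\fp=\fp_3$. The scheme $Y\times_RR_\fp$ is integral, regular and excellent of dimension three. Let $W$ be obtained from it by applying Theorem~\ref{thm.CP} to the ideal generated by $\fa_3$, and let $\rho:W\to\Spec R_\fp$ be the structure map. Then $\bR\rho_*\cO_W=(\bR\pi_*\cO_Y)_\fp$. The claim and Lemma~\ref{lem.localize} give $H^{d-1}_\m(\bR\pi_*\cO_Y)\neq0$.

The statements about $\omega_Y$ follow by duality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.Kunz}]
If $R$ is regular, then $\pd_R\bR\pi_*\cO_Y=d-\depth\bR\pi_*\cO_Y$ by \eqref{eq.AB}. So the first assertion follows from Corollary~\ref{cor.depth2} and part (b) of the Main Theorem.

For a ring essentially of finite type over a field, every alteration is dominated by a regular one \cite{dJ}. Thus the supremum is $d-2$ when the ring is regular. Conversely, by the Main Theorem of \cite{MS}, the ring is regular if all these projective dimensions are finite.
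\end{proof}

Globally, we find that Kawamata--Viehweg vanishing cannot be restored either.

\begin{corollary}
Let $V$ be a projective variety of dimension at least three over a field of characteristic $p>0$, and let $L$ be ample. There is a finite, generically separable cover $V'\to V$ such that every regular alteration $\pi:Y\to V$ factoring through $V'$ has $H^1(Y,\omega_Y\otimes\pi^*L^m)\neq0$ for all $m\gg0$.
\end{corollary}
\begin{proof}
Apply the Main Theorem to the local ring of a closed point, and let $V'$ be the normalization of $V$ in $\Frac S$. Then $R^1\pi_*\omega_Y\neq0$. For $m\gg0$, Serre vanishing identifies the group in question with $H^0(V,R^1\pi_*\omega_Y\otimes L^m)$, which is nonzero.
\end{proof}

\begin{remark}\label{rmk.sharp}
By Corollary~\ref{cor.depth2}, the vanishing \eqref{eq.GR} holds for all normal alterations when $d=2$.

It can also be achieved at the vertex of the cone over a smooth polarized variety $(V,L)$ over a perfect field of characteristic $p$, by a well-known use of Frobenius. The $e$-th Frobenius of $V$ makes the total space of $L^{-p^e}$ a regular alteration of the cone. Its local cohomology in degree $i$ is $\bigoplus_{m>0}H^{i-1}(V,L^{-mp^e})$, which vanishes for $i\leq\dim V$ once $e\gg0$.

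Finally, normality is essential to our argument. Suppose $R$ is regular of characteristic $p$ and $z_1,\dots,z_d$ generate $\m$. Let $Y$ be the base change of the blowup of $\m$ to the algebra $B_d$ of \eqref{eq.B}. Then $Y$ carries an approximate solution along its exceptional divisor, but $\bR\pi_*\cO_Y=B_d$ is free.
\end{remark}

\section{Two related obstructions}

Throughout this section $k$ is an algebraically closed field of characteristic $p>0$, and varieties are integral.

\subsection{Lifting modulo \texorpdfstring{$p^2$}{p squared}}

A homogeneous version of the descent applies to projective varieties, already in dimension two.

\begin{theorem}\label{thm.W2}
Every projective variety $V$ over $k$ of dimension at least two has a finite cover $V'$ with the following property. Each projective variety $Y$ with a surjective morphism to $V'$ carries a globally generated line bundle $N$ of Iitaka dimension $\dim V$ with $H^1(Y,N^{-1})\neq0$. If $Y$ is smooth, then it does not lift to $W_2(k)$.
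\end{theorem}
\begin{proof}
Let $L$ be an ample line bundle on $V$ generated by nonzero sections $y_1,\dots,y_n$. Put $q=p^2$, and now take $r=2n(n-1)$. Consider the polynomials
\[
g_{mj}(X;y^{[q-1]})\qquad\text{and}\qquad y_j^{q-1}y_l\quad(1\leq j,l\leq n).
\]
They are homogeneous of degree $q$ in $(X,y)$, and their number is $(r+n)(n-1)+n^2=(r+1)n$. List them as $H_{ij}$ with $0\leq i\leq r$ and $1\leq j\leq n$. The equations
\begin{equation}\label{eq.homog}
X_{ij}^q=H_{ij}(X,y)
\end{equation}
define a subscheme of the total space of $L^{\oplus(r+1)n}$ that is finite and flat over $V$. Let $V'$ be one of its irreducible components, with the reduced structure.

By a \emph{solution} on $Y$ we mean a line bundle $M$ with generating sections $y_j$ and sections $x_{ij}$ satisfying \eqref{eq.homog}. The pullback of $L$ gives one. Let $(M,y,x)$ be any solution such that a positive power of $M$ is the pullback of $L$.

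On $U_j=\{y_j\neq0\}$, the equations with right side $y_j^{q-1}y_l$ show that $y_l/y_j$ is the $q$-th power of a regular function. Since $Y$ is reduced, $q$-th roots are unique, so these roots satisfy the cocycle condition. They define a line bundle $M'$ with generating sections $y'_j$ such that $M=M'^q$ and $y=y'^{[q]}$.

Work locally, with $M'$ trivialized. Apply Lemma~\ref{lem.minors} to $y'^{[q-1]}$ and raise the coefficients to the $q$-th power. By \eqref{eq.homog}, each $v_{ijl}(x;y^{[q-1]})$ is then a $q$-th power. So for fixed $i$, the sections $x_{ij}/y_j^{q-1}\in\Gamma(U_j,M^{2-q})$ define a global section of the cokernel of the injective $q$-th power map $M'^{\,2-q}\to M^{2-q}$.

We have $H^0(Y,M^{2-q})=0$, because $q>2$. Suppose that also $H^1(Y,M'^{\,2-q})=0$. Then the cokernel has no nonzero sections, so $x_{ij}$ is locally a $q$-th power on $U_j$. The same is then true of
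\[
x_{il}=y_j^{1-q}\bigl(x_{ij}y_l^{q-1}-v_{ijl}(x;y^{[q-1]})\bigr).
\]
Hence $x=x'^{[q]}$ for global sections $x'_{ij}$ of $M'$. As $Y$ is reduced and \eqref{eq.homog} has integer coefficients, $(M',y',x')$ is again a solution.

This cannot be repeated forever, since the pullback of $L$ has positive degree on some curve, and each step divides that degree by $q$. So at some stage $N=M'^{\,q-2}$ satisfies $H^1(Y,N^{-1})\neq0$.

The last assertion now follows from the argument of Deligne, Illusie and Raynaud. Suppose $Y$ is smooth and lifts to $W_2(k)$. By \cite[Th\'eor\`eme 2.1]{DI}, $\tau_{\leq1}F_*\Omega_Y^\bullet\cong\cO_Y\oplus\Omega^1_Y[-1]$, where $F$ is Frobenius. For a line bundle $P$, put $h(P)=h^1(P^{-1})+h^0(\Omega_Y^1\otimes P^{-1})$. Then
\[
h(P)=\dim\mathbb H^1(Y,F_*\Omega_Y^\bullet\otimes P^{-1})\leq h(P^p).
\]
By Mumford \cite{Mum}, a globally generated line bundle $N$ of Iitaka dimension at least two on a normal projective variety has $H^1(N^{-m})=0$ for $m\gg0$. Also $H^0(\Omega_Y^1\otimes N^{-m})=0$ for $m\gg0$, because $\Omega^1_Y$ pushes forward to a torsion-free sheaf on the positive-dimensional image of the map defined by $N$. Therefore $h(N)\leq h(N^{p^e})=0$ for $e\gg0$, a contradiction.
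\end{proof}

\subsection{Graded-commutative dg algebras}

A unital dg algebra $A$ over a $d$-dimensional local ring is \emph{maximal Cohen--Macaulay} if $H^*(A)$ is nonzero and finitely generated, and $H^i_\m(A)=0$ for $i\neq d$; see \cite[\S3]{IMSW}. When $A$ is graded-commutative, the Frobenius of $H^0(A)$ factors through $A$. This lets us apply Bhatt's obstruction \cite{Bha14}, which we use in its \'etale form.

\begin{proposition}\label{prop.cdga}
Let $R$ be the completed section ring of an ample line bundle on an ordinary abelian surface $T$ over $k$. Then no graded-commutative dg $R$-algebra is maximal Cohen--Macaulay.
\end{proposition}
\begin{proof}
Suppose $A$ is one. Put $B=H^0(A)$, a nonzero module-finite $R$-algebra, and let $e=\dim B\leq3$. Let $K$ be the Koszul complex on $e$ elements of $\m$ that form a system of parameters for $B$. Then $K\otimes_RA$ has finite length cohomology, so it is isomorphic to $K\otimes_RH^3_\m(A)[-3]$ in the derived category. Its cohomology therefore lies in degrees at least $3-e$. By Nakayama's lemma, $H^i(A)\neq0$ implies $H^i(K\otimes_RA)\neq0$. Hence $e=3$ and $H^i(A)=0$ for $i<0$.

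We thus have a map $B\simeq\tau_{\leq0}A\to A$, and it is injective on $H^i_\m$ for $i\leq1$. So $H^0_\m(B)=H^1_\m(B)=0$.

The map $a\mapsto a^p$ on $A^0$ is additive, takes values in cycles, and sends boundaries to boundaries. It defines a map of complexes of $R$-modules $A\to F_*B$ whose restriction to $\tau_{\leq0}A$ induces the Frobenius of $B$. Since $H^2_\m(A)=0$, Frobenius acts as zero on $H^2_\m(B)$.

Let $U=\Spec R\setminus\{\m\}$ and $U_B=U\times_RB$. As $T$ is ordinary, it has a tower of connected \'etale $\ZZ/p^m$-covers $T_m$. The pullback of $T_m$ to $U$ is the punctured spectrum of the completed section ring of $T_m$, which is integral. So the tower defines a $\ZZ_p$-extension of $\Frac R$. It cannot split over $U_B$, since $U_B$ has a point whose residue field is finite over $\Frac R$. Every nonzero closed subgroup of $\ZZ_p$ surjects onto $\ZZ/p$, and hence $H^1_{\text{\'et}}(U_B,\ZZ/p)\neq0$.

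Now $\Gamma(U_B,\cO)=B$ is a product of complete local rings with residue field $k$, so $F-1$ is surjective on it. The Artin--Schreier sequence therefore gives a nonzero Frobenius-fixed element of $H^1(U_B,\cO)=H^2_\m(B)$. This is a contradiction.
\end{proof}

\end{document}
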